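\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\Alph{enumi})}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{An Isogeny Theorem for Dynamical Galois Representations}
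\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The periodic points of a rational map over a number field carry commuting actions of the map and of the absolute Galois group. We prove the analogue of Faltings's isogeny theorem for this representation: two rational maps of the same degree have commensurable representations if and only if some common iterate of the pair preserves an algebraic correspondence. The key is a reciprocity law that expresses each multiplier modulo $p$ through the action of inertia on points whose period is divisible by $p$. It also shows that Frobenius traces alone determine the multiplier spectrum. In particular, Doyle's preperiodic Galois representation determines every quadratic map, and a general map of any degree, up to conjugacy.
\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\CC$ be a number field with absolute Galois group $G_K$, and let $f\in K(z)$ have degree $d\ge 2$. We write $f^n$ for the $n$th iterate, $\Fix(f)\subset\PP^1(\Qbar)$ for the set of fixed points, and $\Per(f):=\bigcup_n\Fix(f^n)$. The \textbf{multiplier} $\lambda_f(\alpha)$ of a fixed point $\alpha$ is the derivative of $f$ at $\alpha$ in a local coordinate. The \textbf{multiplier spectrum} of $f$ records, for each $n$, the multipliers of the $d^n+1$ fixed points of $f^n$, counted with multiplicity. We call $f$ \textbf{exceptional} if it is a Latt\`es map or is conjugate to $z^{\pm d}$ or to $\pm T_d$, where $T_d$ is the Chebyshev polynomial.

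The preperiodic points of $f$ form a directed graph on which $G_K$ acts. For quadratic polynomials, Doyle \cite[\S5]{Do} named this action the \textbf{preperiodic Galois representation} $\rho_{f,K}$. He proved that it is surjective for $z^2+t$ over $\CC(t)$, and he proposed comparing it over number fields with the representation on the torsion of an elliptic curve. He asked in particular for an analogue of Serre's open image theorem \cite{Se}. This article concerns the other basic theorem about that representation.

\begin{thm}[Faltings \cite{Fa1}]
Two elliptic curves over $K$ are isogenous over $K$ if and only if their rational Tate modules are isomorphic, and if and only if they have the same number of points modulo almost every prime.
\end{thm}

We are not aware of a dynamical counterpart in the literature. Bridy and Garton \cite{BG} constructed large finite sets of polynomials $z^k+m$ whose reductions have pairwise nonisomorphic graphs for most primes. Their method uses the Galois groups of dynatomic polynomials, which for a given nonexceptional map over a number field are not known in all periods. Our method does not require knowing these groups.

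We need only part of $\rho_{f,K}$. The \textbf{periodic representation} of $f$ is the set $\Per(f)$ with its commuting actions of $G_K$ and $f$. An isomorphism of preperiodic representations restricts to an isomorphism of periodic ones. The next definition replaces isogeny on each side of Faltings's theorem.

\begin{defn}\label{def:main}
Let $f,g\in K(z)$ have degree at least two.
\begin{enumerate}
\item The maps are \textbf{intertwined} if there are $k\ge1$ and an irreducible curve $\Gamma\subset\PP^1\times\PP^1$, neither horizontal nor vertical, with $(f^k\times g^k)(\Gamma)=\Gamma$.
\item Their periodic representations are \textbf{commensurable} if there are $k\ge1$, a finite extension $L/K$, and a set $W\subset\Per(f)\times\Per(g)$, stable under $G_L$ and $f^k\times g^k$, whose two projections are surjective with fibers of bounded size.
\end{enumerate}
\end{defn}

Our main result is the following.

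\begin{thm}\label{thm:main}
Let $f,g\in K(z)$ have the same degree $d\ge2$. Their periodic representations are commensurable if and only if $f$ and $g$ are intertwined.
\end{thm}

There is also a version in terms of point counts. Let $\fp$ be a prime of good reduction, with residue field $k_\fp$ and reduced map $\bar f$. For $n\ge1$ and $j\ge0$, put
\[
N_{n,j}(f,\fp):=\#\{x\in\PP^1(\overline{k}_\fp):\ \bar f^n(x)=x,\ \ \operatorname{Frob}_\fp(x)=\bar f^j(x)\}.
\]

\begin{thm}\label{thm:counts}
Let $f,g\in K(z)$ have degree at least two. Suppose that, for each $n$ and $j$, we have $N_{n,j}(f,\fp)=N_{n,j}(g,\fp)$ for a set of primes of density one. Then $f$ and $g$ have the same degree and the same multiplier spectrum, and they are intertwined. The hypothesis holds if the periodic, or the preperiodic, representations of $f$ and $g$ are isomorphic.
\end{thm}

It follows that $\rho_{z^2+c,K}$ determines $c$, and that a general map of any degree is determined up to conjugacy (Corollary~\ref{cor:conj}). Conjugacy cannot be the conclusion in general, since $V\circ U$ and $U\circ V$ have isomorphic periodic representations for all nonconstant $U,V\in K(z)$.

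\begin{rem}
When both maps are exceptional, our theorems reduce to those of Serre and Faltings, which we use and do not reprove. We do not answer Doyle's open image question, and we make no progress on the uniform boundedness conjecture \cite{MS}.
\end{rem}

The article is organized as follows. In \S\ref{sec:inertia} we prove the reciprocity law (Proposition~\ref{prop:rec}) and use it to pass from Galois actions to identities between multipliers. We must then pass from such identities to an invariant curve. McMullen \cite{Mc} showed that the multiplier spectrum determines a map up to finitely many choices, apart from flexible Latt\`es maps, and Ji and Xie \cite{JX2} showed that it determines a general map. Ji, Xie and Zhang \cite{JXZ} obtained invariant curves for a class of polynomials. We need a statement for arbitrary maps, and we prove one in \S\S\ref{sec:curves}--\ref{sec:relations}. The main theorems are proved in \S\ref{sec:proof}, and \S\ref{sec:app} contains applications and a question.

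\section{Inertia and multipliers}\label{sec:inertia}

We use Fatou's theorem that a rational map has finitely many nonrepelling cycles. The multiplicity of a parabolic point as a fixed point of the iterates is bounded, so $f^n$ has $d^n+O(1)$ distinct fixed points, and all but $O(1)$ of them have nonzero multiplier.

\subsection{A reciprocity law}
Let $\fP$ be a prime of $\Qbar$ above $p$, and let $I\subset G_\QQ$ be its inertia group. If $p$ is unramified in a number field $L$, then $I\subset G_L$. For $e\ge1$, the fundamental character \cite[\S1]{Se}
\[
\theta_e:I\to\overline{\FF}_p^{\,\times},\qquad \theta_e(\sigma):=\sigma(p^{1/e})/p^{1/e}\bmod\fP,
\]
is independent of the choice of root, and $\theta_{ei}^{\,i}=\theta_e$.

\begin{defn}
Let $h$ be a rational map whose coefficients are fixed by $I$. A \textbf{satellite} of $h$ is an $I$-orbit $\Omega\subset\Per(h)$ such that $h(\Omega)=\Omega$ and the exact period of its points is divisible by $p$ but not by $p^2$.
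\end{defn}

Satellites depend only on the periodic representation. The power series argument below is in the spirit of Lubin \cite{Lu}, and the description of the possible periods goes back to Morton and Silverman \cite{MS}.

\begin{prop}\label{prop:rec}
Let $h\in\Qbar(z)$ have degree at least two. For all large $p$ and all $\fP\mid p$, there is a bijection $\alpha\mapsto\Omega_\alpha$ from the fixed points of $h$ with nonzero multiplier to the satellites of $h$, with the following properties.
\begin{enumerate}
\item The points of $\Omega_\alpha$ have exact period $qp$, where $q$ is the order of $\lambda_h(\alpha)$ modulo $\fP$.
\item If $z\in\Omega_\alpha$ and $\sigma\in I$ satisfy $\sigma(z)=h(z)$, then
\[
\theta_{|\Omega_\alpha|}(\sigma)=\lambda_h(\alpha)\bmod\fP .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $L$ be a number field over which $h$ and its fixed points are defined. We take $p$ odd, unramified in $L$, and so large that:
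\begin{itemize}
\item $h$ has good reduction and its distinct fixed points have distinct reductions;
\item the nonzero multipliers of these fixed points are units at $\fP$;
\item no cycle of $h$ has as multiplier a root of unity of order divisible by $p$.
\end{itemize}
Let $R$ be the completed ring of integers of the maximal unramified extension of $\QQ_p$. Using $\fP$, we embed $L$ in $\operatorname{Frac}R$ and identify $I$ with the absolute Galois group of $\operatorname{Frac}R$.

All points of an $I$-orbit have the same reduction. A satellite therefore reduces to a fixed point of $\bar h$, and this is the reduction of a unique $\alpha\in\Fix(h)$. Move $\alpha$ to $0$ by a change of coordinate with good reduction defined over $L$. On the open unit disc we then have $h(z)=\lambda z+\cdots\in R[[z]]$, where $\lambda=\lambda_h(\alpha)$. If $\lambda=0$, then $|h(z)|\le|z|^2$ and the disc contains no other periodic point. So assume that $\lambda$ is a unit, of order $q$ modulo $p$. We must show that the disc contains exactly one satellite.

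For an iterate $H$ of $h$, each difference $H^{j+1}(z)-H^j(z)$ is divisible in $R[[z]]$ by $H(z)-z$. Summing over $0\le j<t$ gives
\begin{equation}\label{eq:E}
H^t(z)-z=(H(z)-z)E_{H,t}(z),\qquad E_{H,t}(z_0)=1+\mu+\dots+\mu^{t-1},
\end{equation}
where $E_{H,t}\in R[[z]]$ and $z_0$ is any fixed point of $H$ in the disc, with multiplier $\mu$.

Suppose a nonzero point of the disc has exact period $m$. Then $(h^m(z)-z)/z$ is not a unit, so $q\mid m$. Write $m=qp^kt$ with $p\nmid t$, and take $H=h^{qp^k}$. Then $E_{H,t}(0)\equiv t$ is a unit, so the point is fixed by $H$. Hence $m=qp^k$.

Now take $H=h^q$ and $E=E_{H,p}$. Since $\lambda^q\equiv1\pmod p$ and $p$ is odd,
\[
E(0)=1+\lambda^q+\dots+\lambda^{q(p-1)}\equiv p\pmod{p^2}.
\]
Also $E\not\equiv0\pmod p$, because $\bar h^{qp}$ is not the identity. By Weierstrass preparation, $E$ is a unit times an Eisenstein polynomial of some degree $e\ge1$. Its zeros form one $I$-orbit $\Omega_\alpha$ of size $e$, and each has valuation $1/e$.

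No zero of $E$ is fixed by $H$, since by \eqref{eq:E} its multiplier would be a primitive $p$th root of unity. So $\Omega_\alpha$ is exactly the set of points of exact period $qp$ in the disc. It is stable under $h$, and it is the only satellite there. This proves the bijection and (A).

For $z\in\Omega_\alpha$, the element $z/p^{1/e}$ is a unit, and $I$ fixes its residue. If $\sigma(z)=h(z)$, then
\[
\theta_e(\sigma)\equiv\frac{\sigma(z)}{z}=\frac{h(z)}{z}\equiv\lambda\pmod\fP.\qedhere
\]
\end{proof}

\begin{ex}
For $h=z^2$ and $\alpha=1$, the satellite consists of the primitive $p^k$th roots of unity, where $p^{k-1}$ exactly divides $2^q-1$. Part (B) says that if $\sigma(\zeta)=\zeta^2$, then $\sigma(\zeta-1)/(\zeta-1)\equiv2$. The proposition thus extends the familiar relation between the cyclotomic and fundamental characters.
\end{ex}

\subsection{Recovering the multiplier spectrum}
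Fix $n$. For almost every $\fp$, reduction is a bijection from $\Fix(f^n)$ to $\Fix(\bar f^n)$. By the Chebotarev density theorem, the hypothesis of Theorem~\ref{thm:counts} is therefore equivalent to
\begin{equation}\label{eq:traces}
\#\{x\in\Fix(f^n):\sigma x=f^jx\}=\#\{y\in\Fix(g^n):\sigma y=g^jy\}
\end{equation}
for all $\sigma\in G_K$, $n\ge1$ and $j\ge0$. This clearly holds when the periodic representations are isomorphic.

\begin{prop}\label{prop:spectrum}
If \eqref{eq:traces} holds, then $f$ and $g$ have the same degree and the same multiplier spectrum.
\end{prop}

\begin{proof}
Taking $\sigma=1$ and $j=0$ shows that $f^n$ and $g^n$ have equally many fixed points, so the degrees agree. Put $h=f^n$. We show that the left side of \eqref{eq:traces} determines the multipliers of $h$.

Let $p$ be a large prime that splits completely in a number field containing $K$ and the fixed points of $f^n$ and $g^n$. The multipliers then reduce into $\FF_p$. Fix $q\mid p-1$. For $\sigma\in I$, let $T(\sigma)$ be the number of points $x$ of exact period $qp$ under $h$ with $\sigma x=hx$. By M\"obius inversion, $T$ is determined by \eqref{eq:traces}. Every point counted lies in a satellite $\Omega_\alpha$ for which $\bar\lambda:=\lambda_h(\alpha)\bmod\fP$ has order $q$.

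Let $P\subset I$ be the wild inertia group, and let $\gamma$ topologically generate $I/P$. Write $|\Omega_\alpha|=p^ke$ with $p\nmid e$. Since $\Omega_\alpha$ is a union of cycles of length $qp$, we have $e=\nu q$ for some integer $\nu$. The $P$-orbits in $\Omega_\alpha$ have $p$-power size, and the procyclic group $I/P$, of order prime to $p$, permutes them transitively. Hence there are $e$ of them, and $I/P$ acts on them through its quotient of order $e$, which is given by $\theta_e$.

The map $h$ commutes with $I$. By Proposition~\ref{prop:rec}(B), it permutes these $P$-orbits as does any $\sigma$ with $\theta_e(\sigma)=\bar\lambda^{p^k}=\bar\lambda$. Write $\bar\lambda=\theta_q(\gamma)^u$ with $u\in(\ZZ/q\ZZ)^\times$. For $t\in\ZZ$, the average of $\#\{x\in\Omega_\alpha:\sigma x=hx\}$ over $\sigma\in\gamma^tP$ is the number of $P$-orbits on which $\gamma^t$ and $h$ agree. This number is $\nu q$ if $t\equiv\nu u\pmod{\nu q}$, and is zero otherwise. Thus $T$ determines the function
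\[
t\longmapsto\sum_\alpha \nu_\alpha q\,\chi_{\nu_\alpha,u_\alpha}(t),
\]
where $\chi_{\nu,u}$ is the indicator function of $\nu u+\nu q\ZZ$.

The functions $\chi_{\nu,u}$ are linearly independent. Indeed, given a relation, choose a term $\chi_{\nu,u}$ with nonzero coefficient and minimal $\nu$. Choose an integer $u'\equiv u\pmod q$ prime to every first index that occurs. If $\chi_{\nu_1,u_1}(\nu u')\ne0$, then $\nu_1\mid\nu$, so $\nu_1=\nu$ and $u_1=u$. Evaluating the relation at $\nu u'$ gives a contradiction.

So $T$ determines the multiset of the $u_\alpha$. Letting $q$ vary, we find that the nonzero multipliers of $f^n$ and $g^n$, listed once for each distinct fixed point, agree as multisets modulo $\fP$. This holds for infinitely many $p$, so the multisets are equal. The numbers of zero multipliers then agree too. Finally, only fixed points of multiplier $1$ can be multiple, and both maps have $d^n+1$ fixed points with multiplicity.
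\end{proof}

\subsection{Commensurable representations}
Commensurability gives a weaker relation between multipliers, but one that will suffice.

\begin{defn}\label{def:related}
Let $f$ and $g$ have degree $d$. The pair $(f,g)$ has \textbf{related multipliers} if there are positive integers $r,s,s'$ and a constant $c>0$ with the following property. For infinitely many $n$, there are at least $cd^n$ pairs $(x,y)\in\Fix(f^n)\times\Fix(g^{rn})$, no two sharing a coordinate, with
\[
\lambda_{f^n}(x)^{s}=\lambda_{g^{rn}}(y)^{s'}\ne0 .
\]
\end{defn}

\begin{prop}\label{prop:comm}
Suppose $f$ and $g$ have degree $d$ and satisfy Definition~\ref{def:main}(B) with $k=1$ and $L=K$. Then $(f,g)$ has related multipliers.
\end{prop}

\begin{proof}
Let $b$ bound the fibers of $W$, and put $r=b!$. Fix $n$, and write $h=f^n$ and $h'=g^n$. Choose $p>b$, unramified in $K$, so large that Proposition~\ref{prop:rec} applies to $h$ and $(h')^r$. We also require that distinct numbers among the powers $\lambda^i$, where $1\le i\le rb$ and $\lambda$ is the multiplier of a fixed point of $h$ or $(h')^r$, have distinct reductions.

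Let $\alpha\in\Fix(h)$ have multiplier $\lambda\ne0$. Choose $z\in\Omega_\alpha$, then $\sigma\in I$ with $\sigma z=hz$, and $w$ with $(z,w)\in W$. The map $\sigma^{-1}\circ(h\times h')$ permutes the fiber of $W$ over $z$. Its $r$th power is the identity there, so $\sigma^rw=(h')^rw$.

The period of $(z,w)$ under $h\times h'$ is obtained from that of $z$, and also from that of $w$, by multiplying by an integer at most $b$. Since $p>b$, the period of $w$ under $(h')^r$ is divisible by $p$ exactly once. Hence $Iw$ is a satellite $\Omega_{\alpha'}$ of $(h')^r$. Let $\lambda'$ be the multiplier of $\alpha'$.

In the same way, the $I$-orbit of $(z,w)$ has size $e=i|\Omega_\alpha|=i'|\Omega_{\alpha'}|$ with $i,i'\le b$. Proposition~\ref{prop:rec}(B) gives
\[
\lambda\equiv\theta_e(\sigma)^{i},\qquad\lambda'\equiv\theta_e(\sigma)^{ri'}.
\]
So $\lambda^{ri'}$ and $(\lambda')^i$ are congruent, and therefore equal.

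The map $\alpha\mapsto\alpha'$ is at most $b$-to-one, since a given point of $\Omega_{\alpha'}$ has a partner in $\Omega_\alpha$ for each $\alpha$ mapping to $\alpha'$. Taking the most frequent value of $(i,i')$ leaves at least $(d^n-O(1))/b^3$ pairs with distinct coordinates. Some value of $(i,i')$ serves for infinitely many $n$.
\end{proof}

\section{Preperiodic points on curves}\label{sec:curves}

In this section and the next, $f,g\in K(z)$ have degree $d$, and $f$ is not exceptional. Implied constants may depend on $K$, $f$ and $g$. The \textbf{degree} of a curve in $\PP^1\times\PP^1$ is the sum of its two bidegrees. Let $\omega$ be the Fubini--Study form of mass one. The measure of maximal entropy of $f$ is $\mu_f=\omega+dd^cG_f$, with $G_f$ H\"older continuous. It has no atoms and satisfies $f^*\mu_f=d\mu_f$.

\begin{prop}\label{prop:MM}
If $f$ and $g$ are not intertwined, there is a constant $C$ such that every irreducible curve over $\Qbar$ of degree $D$, neither horizontal nor vertical, contains at most $CD^C$ preperiodic points of $f\times g$.
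\end{prop}

Finiteness for each curve is due to Ghioca, Nguyen and Ye \cite{GNY}, and bounds for curves of fixed degree appear in \cite{MaS,JY}. We follow the general plan of \cite{GNY}, which passes from small points to an identity of measures, but we keep track of $D$. The last step uses the following theorem.

\begin{thm}[{Ji--Xie \cite[Thm.~1.7]{JX1}}]\label{thm:JX}
Let $f$ be nonexceptional, and let $h$ be an injective holomorphic map on a round disc that meets the Julia set of $f$. Suppose $h^*\mu_g=\kappa\mu_f$ on this disc for some $\kappa>0$. Then the graph of $h$ lies in an irreducible algebraic curve that is preperiodic under $f^k\times g^l$ for some $k,l\ge1$.
\end{thm}

In our situation this conclusion implies that $f$ and $g$ are intertwined. Some image of the curve is invariant under a map $f^{k'}\times g^{l'}$ and dominates both factors. The induced self-map of that image has degree $d^{k'}=d^{l'}$, so $k'=l'$.

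\subsection{An energy estimate}

\begin{lem}\label{lem:energy}
Let $\Gamma$ be an irreducible curve over $\Qbar$ whose projections have degrees $a,b\ge1$, and put $D=a+b$. Suppose $\Gamma$ contains at least $5d^{4n}D^2$ preperiodic points. Then some $G_K$-conjugate of $\Gamma$, with normalization $Y$ and projections $\pi_1,\pi_2$, carries a smooth real function $w$ on $Y(\CC)$ such that
\[
dd^cw=\frac{(f^n\pi_1)^*\omega}{d^na}-\frac{(g^n\pi_2)^*\omega}{d^nb},\qquad\int_Ydw\wedge d^cw\ll d^{-n}.
\]
\end{lem}

\begin{proof}
Put $A=d^na$ and $B=d^nb$. Let $\Gamma'=(f^n\times g^n)(\Gamma)$ have degree $\Delta$ and defining form $P$, and let $k$ be the degree of $\Gamma\to\Gamma'$. Then $k\Delta=A+B$, so $\Delta\le d^nD$. Since $f^n\times g^n$ has degree $d^{2n}$, the curve $\Gamma'$ contains at least $S:=4\Delta^2+1$ preperiodic points. Their Weil heights are $O(1)$.

Consider the space $V$ of forms of bidegree $(4\Delta,4\Delta)$ that vanish at $S$ of these points. We have $\dim V\ge S$. Each linear condition has height $O(\Delta)$, so $V$ has height $O(S\Delta)$. The absolute Siegel lemma \cite[Lemme~4.7]{DP} provides a nonzero element of $V$ of height at most $h(V)/\dim V+\log\dim V+1$, which is $O(\Delta)$. By B\'ezout's theorem, $P$ divides this form. Gelfond's inequality \cite[\S1.6]{BoG} then gives $h(P)\ll\Delta$.

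Choose a number field $L\supset K$ over which $\Gamma$ is defined. Take a regular projective model over $\mathcal O_L$ of the normalization of $\Gamma$ on which $f^n\pi_1$ and $g^n\pi_2$ extend to morphisms to $\PP^1_{\mathcal O_L}$. Let $\mathcal A$ and $\mathcal B$ be the pullbacks of $\mathcal O(1)$ with its Fubini--Study metric. By the projection formula, $\mathcal A^2$ and $\mathcal B^2$ are nonnegative, and $\mathcal A\cdot\mathcal B$ is $k$ times the corresponding intersection number on the closure of $\Gamma'$. The formula for the height of a hypersurface \cite{BGS} gives
\[
\mathcal A\cdot\mathcal B\le k[L:\QQ]\bigl(h(P)+O(\Delta)\bigr)\ll[L:\QQ](A+B).
\]

The hermitian $\QQ$-line bundle $\mathcal M=\mathcal A/A-\mathcal B/B$ has degree zero on the generic fiber. At each embedding $\tau:L\to\CC$, its curvature is therefore $dd^cw_\tau$ for a smooth function $w_\tau$. Twisting by the $w_\tau$ makes the metrics flat, and the resulting bundle has nonpositive self-intersection by the arithmetic Hodge index theorem \cite{Fa2}. Hence
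\[
\sum_\tau\int dw_\tau\wedge d^cw_\tau\ll-\mathcal M^2\le\frac{2\,\mathcal A\cdot\mathcal B}{AB}\ll[L:\QQ]\,d^{-n}.
\]
Among the $[L:K]$ embeddings that are the identity on $K$, take the one with the smallest integral.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:MM}}
Suppose there are curves $\Gamma_i$, of degree $D_i$, with more than $iD_i^{\,i}$ preperiodic points. We can apply Lemma~\ref{lem:energy} with integers $n_i$ such that $d^{n_i}/D_i^{\,C}\to\infty$ for every $C$. We drop the index $i$ for the moment. Since $\mu_f=d^{-n}(f^n)^*\omega+d^{-n}dd^c(G_f\circ f^n)$, and likewise for $g$, we have
\begin{equation}\label{eq:measures}
\pi_1^*\mu_f/a-\pi_2^*\mu_g/b=dd^c(w+\epsilon),\qquad\sup|\epsilon|\ll d^{-n}.
\end{equation}

Fix, independently of $i$, a disc $U$ meeting the Julia set of $f$, an integer $t\ge1$, and two univalent branches $\beta_0,\beta_1:U\to U$ of $f^{-t}$ with disjoint images. To obtain them, take a small disc around a repelling periodic point outside the critical orbits. Use one branch fixing that point, and one sending it to another of its iterated preimages in the disc.

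Let $m$ be minimal with $2^m>D^2$. The $2^m$ compositions of length $m$ of $\beta_0$ and $\beta_1$ have disjoint images. The genus of $Y$ is at most $(a-1)(b-1)$, so $\pi_1$ has at most $2ab<D^2$ branch values. One of the compositions, say $\beta$, thus lifts to an injective map $\iota:U\to Y$ with $\pi_1\iota=\beta$. We have $\beta^*\mu_f=d^{-tm}\mu_f$.

Choose $j\ge0$ so that $\kappa:=d^{\,j-tm}b/a$ lies in $[1,d)$, and set $h=g^j\pi_2\iota$. By \eqref{eq:measures},
\[
h^*\mu_g=\kappa\mu_f-d^jb\;dd^c\bigl((w+\epsilon)\circ\iota\bigr)\quad\text{on }U,
\]
and $d^jb\le D^{O(1)}$. As $\iota$ is injective and holomorphic, the Dirichlet integral of $w\circ\iota$ is at most that of $w$. Against a fixed test function, the last term is therefore $O(D^{O(1)}d^{-n/2})$, which tends to zero. After passing to a subsequence, we have holomorphic maps $h_i:U\to\PP^1$ with $h_i^*\mu_g\to\kappa\mu_f$ weakly, for some $\kappa\in[1,d]$.

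The family $(h_i)$ is normal. Otherwise, by Zalcman's lemma, a subsequence of rescalings $h_i(z_i+\rho_i\zeta)$, with $z_i\to z_0\in U$ and $\rho_i\to0$, converges to a nonconstant map $H:\CC\to\PP^1$. The measure $H^*\mu_g$ is nonzero, since $H$ omits at most two points. Pullbacks of $\mu_g$ vary continuously under locally uniform convergence, because $G_g$ is continuous. So $\kappa\mu_f$ would have an atom at $z_0$, which is impossible.

A limit $h$ of the $h_i$ satisfies $h^*\mu_g=\kappa\mu_f$, so it is nonconstant. It is injective on some small disc meeting the Julia set. By Theorem~\ref{thm:JX}, $f$ and $g$ are intertwined, a contradiction.\qed

\section{Relations between multipliers}\label{sec:relations}

\begin{prop}\label{prop:rigid}
If $f$ is not exceptional and $(f,g)$ has related multipliers, then $f$ and $g$ are intertwined.
\end{prop}

The logarithm of a multiplier is a sum along a cycle, and in period $n$ its variance has order $n$. A relation between multipliers thus forces a correlation of order $1/n$ between matched points. We show that this is too large unless many matched points lie on a curve of small degree.

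\subsection{Two inputs}
The first input is Yap's quantitative equidistribution theorem, which we state for the maps that we need.

\begin{thm}[{Yap \cite[Thm.~1.2]{Ya}}]
Let $f_1,f_2\in K(z)$ have degree $d\ge2$. There are constants $c_1,c_2,c_3$ with the following property. For $0<\varepsilon<1$ and smooth $\varphi:\PP^1(\CC)^2\to\mathbb R$, there is a curve $Z$ over $K$, of degree at most $c_1\varepsilon^{-c_2}$, such that the average of $\varphi$ on the $G_K$-orbit of any preperiodic point of $f_1\times f_2$ outside $Z$ is within $c_3\varepsilon(1+\|\varphi\|_{C^3})$ of $\int\varphi\,d(\mu_{f_1}\times\mu_{f_2})$.
\end{thm}

Let $\nu$ be a $G_K$-invariant probability measure on finitely many preperiodic points of $f_1\times f_2$. Decompose it into Galois orbits. We find that for every $A>0$ there is $B$, independent of $\nu$, such that for $n\ge2$ and $\|\varphi\|_{C^3}\le n^A$,
\begin{equation}\label{eq:equi2}
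\Bigl|\int\varphi\,d\nu-\int\varphi\,d(\mu_{f_1}\times\mu_{f_2})\Bigr|\le n^{-A}+2n^A\max_{\deg Z\le n^B}\nu(Z).
\end{equation}
Now let $\xi$ be such a measure on the preperiodic points of $f_1$, with atoms $O(d^{-n})$. A curve of degree $D$ has $(\xi\times\xi)$-mass $O(Dd^{-n})$. So \eqref{eq:equi2}, with $f_2=f_1$, gives for each fixed $A$
\begin{equation}\label{eq:equi1}
\int\varphi\,d\xi=\int\varphi\,d\mu_{f_1}+O(n^{-A})\qquad\text{if }\|\varphi\|_{C^3}\le n^A .
\end{equation}

The second input concerns $u:=\log\|f'\|$, where the norm is taken in the spherical metric. The covariances $c_j:=\Cov_{\mu_f}(u,u\circ f^j)$ decay exponentially \cite{DS}. The asymptotic variance
\[
\varsigma^2:=c_0+2\sum_{j\ge1}c_j
\]
vanishes exactly when $u-\int u\,d\mu_f$ is a coboundary in $L^2(\mu_f)$. By Zdunik's theorem \cite{Zd} (see also \cite{PUZ}), this happens only for exceptional maps. Hence $\varsigma^2>0$.

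\subsection{Proof of Proposition~\ref{prop:rigid}}
Let $n$ tend to infinity through the integers in Definition~\ref{def:related}. Implied constants may now also depend on $r,s,s',c$.

\emph{Step 1: a measure on matched points.} For $\zeta\in\Qbar^\times$, put
\[
P_\zeta=\{x\in\Fix(f^n):\lambda_{f^n}(x)^s=\zeta\},\qquad Q_\zeta=\{y\in\Fix(g^{rn}):\lambda_{g^{rn}}(y)^{s'}=\zeta\}.
\]
Let $m_\zeta=\min(|P_\zeta|,|Q_\zeta|)$ and $m=\sum m_\zeta$, so that $m\ge cd^n$. Let $\nu$ spread mass $m_\zeta/m$ uniformly over each $P_\zeta\times Q_\zeta$. This probability measure is invariant under $G_K$, under $f\times\mathrm{id}$, and under $\mathrm{id}\times g$. Every horizontal or vertical line has mass at most $1/m$. Thus \eqref{eq:equi1} applies to both marginals. We call the first marginal $\xi$.

\emph{Step 2: truncation.} The function $\varrho=\|f'\|^2$ is smooth and has finitely many zeros, each of finite order. Put $u_\delta=\frac12\log(\varrho+\delta^2)$, and define $v_\delta$ in the same way for $g$. Since $G_f$ is H\"older, a disc of small radius has $\mu_f$-mass at most a fixed positive power of that radius. Consequently, for some $0<\eta\le1$,
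\[
\|u_\delta-u\|_{L^2(\mu_f)}\ll\delta^\eta,\qquad\int\frac{\delta}{\varrho+\delta}\,d\mu_f\ll\delta^\eta,
\]
and similarly for $g$. Take $\delta=n^{-4/\eta}$. Then $u_\delta$, $v_\delta$ and $\delta/(\varrho+\delta)$ have $C^3$-norm $n^{O(1)}$. Define
\[
X=\sum_{i<n}u_\delta(f^ix),\qquad Y=\sum_{j<rn}v_\delta(g^jy).
\]

By \eqref{eq:equi1}, $\xi(\varrho<\delta)\ll n^{-4}$, and likewise for $g$ and the second marginal. So, outside a set of $\nu$-measure $O(n^{-3})$, the squared derivatives are at least $\delta$ along both cycles. On this good set, $X$ and $Y$ are within $O(n\delta)$ of $\log|\lambda_{f^n}(x)|$ and $\log|\lambda_{g^{rn}}(y)|$, so $sX-s'Y=O(n\delta)$. Everywhere, $X$ and $Y$ are $O(n\log n)$. Therefore
\begin{equation}\label{eq:close}
\int(sX-s'Y)^2\,d\nu=o(1).
\end{equation}

\emph{Step 3: the variance of $X$.} Put $C_j=\Cov_\xi(u_\delta,u_\delta\circ f^j)$. Then $C_j=C_{n-j}$ and $\Var X=n\sum_{j=0}^{n-1}C_j$. Fix $A\ge3$ such that $u_\delta(x)u_\delta(x')$ has $C^3$-norm at most $n^A$ for large $n$. Take $B$ from \eqref{eq:equi2} for $f\times f$, and let $J=\lceil B\log_dn\rceil$.

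For $j\le J$, the function $u_\delta\cdot(u_\delta\circ f^j)$ has $C^3$-norm $n^{O(1)}$. So \eqref{eq:equi1} and Step 2 give $C_j=c_j+O(n^{-3})$.

For $J<j\le n/2$, push $\xi$ forward to the graph of $f^j$. This graph is irreducible of degree greater than $n^B$. A curve of degree at most $n^B$ meets it in at most $n^Bd^{n/2}$ points, which have total mass $O(n^Bd^{-n/2})$. So \eqref{eq:equi2} and \eqref{eq:equi1} give $C_j=O(n^{-3})$. Summing over $j$, we obtain
\begin{equation}\label{eq:var}
\Var X=(\varsigma^2+o(1))\,n .
\end{equation}

\emph{Step 4: conclusion.} By \eqref{eq:close}, \eqref{eq:var} and the Cauchy--Schwarz inequality,
\[
\Cov_\nu(X,Y)=(s\varsigma^2/s'+o(1))\,n.
\]
Since $\nu$ is invariant under $f\times\mathrm{id}$ and $\mathrm{id}\times g$ separately, the left side equals $rn^2\Cov_\nu(u_\delta(x),v_\delta(y))$. Hence
\begin{equation}\label{eq:cov}
\Cov_\nu(u_\delta(x),v_\delta(y))\gg1/n .
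\end{equation}

Suppose $f$ and $g$ are not intertwined. For any fixed $B$, Proposition~\ref{prop:MM} and the bound for lines in Step 1 show that every curve over $K$ of degree at most $n^B$ has $\nu$-mass at most $n^{O(1)}d^{-n}$. Apply \eqref{eq:equi2} to $u_\delta(x)v_\delta(y)$ and \eqref{eq:equi1} to each factor. As $\mu_f\times\mu_g$ is a product measure, the covariance in \eqref{eq:cov} is $O(n^{-2})$. This is a contradiction.\qed

\section{The isogeny theorem}\label{sec:proof}

\subsection{Exceptional maps}
Multipliers cannot separate flexible Latt\`es maps of the same degree, so here we use the Galois action directly.

\begin{lem}\label{lem:exc}
Let $f,g\in K(z)$ be exceptional of degree $d$, with related multipliers. Suppose that the subgroup of $G_K$ fixing $\Per(g)$ pointwise has orbits of bounded size on $\Per(f)$, and that the same holds with $f$ and $g$ interchanged. Then $f$ and $g$ are intertwined.
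\end{lem}

\begin{proof}
There are a group $\GG$, which is $\GG_m$ or an elliptic curve, an endomorphism $\alpha$ of $\GG$, and a nonconstant map $\Theta:\GG\to\PP^1$ with $f\Theta=\Theta\alpha$. (A translation part is removed by moving the origin to a fixed point.) We identify $\alpha$ with its derivative, so that $d=|\alpha|$ for $\GG_m$ and $d=|\alpha|^2$ for an elliptic curve. Define $\GG',\alpha',\Theta'$ in the same way for $g$. Enlarge $K$ so that these data, all endomorphisms, and the points omitted by $\Theta$ and $\Theta'$ are defined over it.

Apart from a finite set of points, every fixed point of $f^n$ has multiplier $\alpha^n$ times a root of unity, and similarly for $g$. Since the multipliers are related, $\alpha^i=(\alpha')^{i'}$ for some $i,i'\ge1$.

Let $H=\Gal(\Qbar/K(\GG'_{\rm tors}))$. Every periodic point of $g$ in the image of $\Theta'$ comes from a torsion point, so $H$ fixes $\Per(g)$. For primes $\ell\nmid d$ we have $\Theta(\GG[\ell])\subset\Per(f)$. Thus the orbits of $H$ on $\GG[\ell]$ are bounded independently of $\ell$. The same holds with the two groups interchanged.

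Suppose $\GG$ and $\GG'$ are not isogenous over $\Qbar$. We may assume that $\GG$ is an elliptic curve, and that it has no complex multiplication if either group is such a curve.

If $\GG$ has no complex multiplication, the image of $H$ on $\GG[\ell]$ contains $\mathrm{SL}_2(\FF_\ell)$ for large $\ell$. When $\GG'$ is $\GG_m$ or has complex multiplication, this follows from Serre's open image theorem, as $H$ contains the commutator subgroup of $G_K$. Otherwise it follows from \cite[Th.~6]{Se} and \cite{Fa1}: the joint adelic image is open in the group of pairs with equal determinants. The orbits are then unbounded.

If $\GG$ has complex multiplication, choose a large $\ell$ that is inert in its CM field and, if $\GG'$ is elliptic, split in the CM field of $\GG'$. Inertia at $\ell$ acts on $\GG'_{\rm tors}$ through the $\ell$-adic cyclotomic character. It acts on $\GG[\ell]$ through a character onto $\FF_{\ell^2}^\times$ \cite[Prop.~12]{Se}. The kernel of the cyclotomic character on inertia lies in $H$ and has orbits of size $\ell+1$ on $\GG[\ell]$. Again the orbits are unbounded.

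Hence there is an isogeny $\psi:\GG\to\GG'$. Then $|\alpha|=|\alpha'|>1$, so $i=i'$ and $\psi\alpha^i=(\alpha')^i\psi$. The closure of the image of $(\Theta,\Theta'\psi)$ is invariant under $f^i\times g^i$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose $\Gamma$ is invariant under $f^k\times g^k$, and let $W=\Gamma\cap(\Per(f)\times\Per(g))$. The fibers of $W$ are bounded by the degree of $\Gamma$. If $f^{kn}(x)=x$, then $g^{kn}$ maps the finite nonempty fiber of $\Gamma$ over $x$ into itself, so this fiber contains a periodic point. By symmetry, both projections of $W$ are surjective. Since $\Gamma$ has infinitely many algebraic points, it is defined over a finite extension $L/K$, and $W$ is stable under $G_L$.

Conversely, suppose the representations are commensurable. We may replace $f,g,K$ by $f^k,g^k,L$. By Proposition~\ref{prop:comm}, both $(f,g)$ and $(g,f)$ have related multipliers. If one of the maps is nonexceptional, we apply Proposition~\ref{prop:rigid}. Otherwise, note that the subgroup fixing $\Per(g)$ preserves each fiber of $W\to\Per(g)$, so it has bounded orbits on $\Per(f)$. By symmetry, Lemma~\ref{lem:exc} applies.
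\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counts}]
We saw that the hypothesis is equivalent to \eqref{eq:traces}, and that it holds for isomorphic representations. By Proposition~\ref{prop:spectrum}, the degrees and the multiplier spectra agree. In particular the multipliers are related, in either order, with $r=s=s'=1$. Taking $j=0$ in \eqref{eq:traces} shows that an element of $G_K$ fixes $\Per(f)$ pointwise if and only if it fixes $\Per(g)$ pointwise. So either Proposition~\ref{prop:rigid} or Lemma~\ref{lem:exc} applies.
\end{proof}

\section{What the representation determines}\label{sec:app}

In many cases Theorem~\ref{thm:counts} recovers the map itself.

\begin{cor}\label{cor:conj}
Let $f$ have degree $d$, and suppose $f$ and $g$ satisfy the hypothesis of Theorem~\ref{thm:counts}.
\begin{enumerate}
\item If $f$ is not a flexible Latt\`es map, then $g$ lies in a finite set of conjugacy classes depending only on $f$.
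\item If $f$ lies outside a certain proper Zariski closed subset of the space of degree $d$ maps, then $g$ is conjugate to $f$ over $\Qbar$.
\item If $d=2$, then $g$ is conjugate to $f$ over $\Qbar$. In particular, $\rho_{z^2+c,K}\cong\rho_{z^2+c',K}$ only if $c=c'$.
\end{enumerate}
\end{cor}

\begin{proof}
The two maps have the same multiplier spectrum. Part (A) is then McMullen's theorem \cite{Mc}, and (B) is the generic injectivity theorem of Ji and Xie \cite[Thm.~1.3]{JX2}. For (C), a quadratic map is determined up to conjugacy by the multipliers of its fixed points \cite{Mi}. For $z^2+c$, their second elementary symmetric function is $4c$.
\end{proof}

An isogeny has a dual, and there is a similar statement here. Following Pakovich \cite{Pa}, call $f$ a \textbf{generalized Latt\`es map} if there is a nontrivial orbifold weight $\nu$ on $\PP^1$ with $\nu(f(z))=\nu(z)\gcd(\deg_zf,\nu(f(z)))$ for all $z$. A map has this property if and only if its iterates do.

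\begin{cor}
Let $f,g\in K(z)$ have the same degree $d\ge2$, and suppose neither is a generalized Latt\`es map. The following are equivalent.
\begin{enumerate}
\item The periodic representations of $f$ and $g$ are commensurable.
\item There are $l\ge1$ and $U,V\in\Qbar(z)$ with $f^l=V\circ U$ and $g^l=U\circ V$.
\item For some $l\ge1$, the periodic representations of $f^l$ and $g^l$ are isomorphic over a finite extension of $K$.
\end{enumerate}
\end{cor}

\begin{proof}
Assume (A). By Theorem~\ref{thm:main}, some curve dominating both factors is invariant under $F_1\times F_2$, where $F_1=f^k$ and $F_2=g^k$. By \cite[Thm.~1.1]{Pa}, there are rational functions $X_i,Y_i,B$ and an integer $m\ge0$ such that, for $i=1,2$,
\[
F_iX_i=X_iB,\qquad Y_iF_i=BY_i,\qquad X_iY_i=F_i^m,\qquad Y_iX_i=B^m .
\]
Put $U=X_2Y_1F_1$ and $V=X_1Y_2$. Then $VU=F_1^{2m+1}$ and $UV=F_2^{2m+1}$. Both $U$ and $V$ send periodic points to periodic points, so they are defined over $\Qbar$. This gives (B).

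Given (B), the map $U$ is a bijection $\Per(f)\to\Per(g)$ that carries $f^l$ to $g^l$ and is equivariant over its field of definition. This gives (C). Finally, the graph of an isomorphism as in (C) is a set $W$ as in Definition~\ref{def:main}.
\end{proof}

Our proofs use only periodic points, which cannot distinguish $V\circ U$ from $U\circ V$. The map $U$ is not injective on strictly preperiodic points when $\deg U\ge2$, so Doyle's full representation may carry more information. Beyond the cases in Corollary~\ref{cor:conj}, we do not know the answer to the following question.

\begin{ques}
Let $f,g\in K(z)$ be nonexceptional. If $\rho_{f,K}\cong\rho_{g,K}$, must $f$ and $g$ be conjugate?
\end{ques}

\begin{thebibliography}{99}

\bibitem{BoG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem{BGS} J.-B. Bost, H. Gillet, and C. Soul\'e, \emph{Heights of projective varieties and positive Green forms}, J. Amer. Math. Soc. \textbf{7} (1994).

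\bibitem{BG} A. Bridy and D. Garton, \emph{Dynamically distinguishing polynomials}, arXiv:1609.09186.

\bibitem{DP} S. David and P. Philippon, \emph{Minorations des hauteurs normalis\'ees des sous-vari\'et\'es des tores}, Ann. Scuola Norm. Sup. Pisa \textbf{28} (1999).

\bibitem{DS} T.-C. Dinh and N. Sibony, \emph{Decay of correlations and the central limit theorem for meromorphic maps}, Comm. Pure Appl. Math. \textbf{59} (2006).

\bibitem{Do} J. R. Doyle, \emph{Dynamical modular curves for quadratic polynomial maps}, arXiv:1707.02257.

\bibitem{Fa1} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983).

\bibitem{Fa2} G. Faltings, \emph{Calculus on arithmetic surfaces}, Ann. of Math. \textbf{119} (1984).

\bibitem{GNY} D. Ghioca, K. D. Nguyen, and H. Ye, \emph{The dynamical Manin--Mumford conjecture and the dynamical Bogomolov conjecture for split rational maps}, J. Eur. Math. Soc. \textbf{21} (2019).

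\bibitem{JX1} Z. Ji and J. Xie, \emph{Local rigidity of Julia sets}, arXiv:2302.02562.

\bibitem{JX2} Z. Ji and J. Xie, \emph{The multiplier spectrum morphism is generically injective}, arXiv:2309.15382.

\bibitem{JXZ} Z. Ji, J. Xie, and G.-R. Zhang, \emph{Rigidity of Lyapunov exponents for polynomials}, arXiv:2603.21179.

\bibitem{JY} Z. Ji and J. W. Yap, \emph{Non-Archimedean rigidity and the uniform dynamical Manin--Mumford for $(\PP^1)^n$}, arXiv:2610.40152.

\bibitem{Lu} J. Lubin, \emph{Nonarchimedean dynamical systems}, Compositio Math. \textbf{94} (1994).

\bibitem{MaS} N. M. Mavraki and H. Schmidt, \emph{On the dynamical Bogomolov conjecture for families of split rational maps}, Duke Math. J. \textbf{174} (2025).

\bibitem{Mc} C. McMullen, \emph{Families of rational maps and iterative root-finding algorithms}, Ann. of Math. \textbf{125} (1987).

\bibitem{Mi} J. Milnor, \emph{Geometry and dynamics of quadratic rational maps}, Experiment. Math. \textbf{2} (1993).

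\bibitem{MS} P. Morton and J. H. Silverman, \emph{Rational periodic points of rational functions}, Internat. Math. Res. Notices (1994).

\bibitem{Pa} F. Pakovich, \emph{Invariant curves for endomorphisms of $\PP^1\times\PP^1$}, arXiv:1904.10952.

\bibitem{PUZ} F. Przytycki, M. Urba\'nski, and A. Zdunik, \emph{Harmonic, Gibbs and Hausdorff measures on repellers for holomorphic maps, I}, Ann. of Math. \textbf{130} (1989).

\bibitem{Se} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. \textbf{15} (1972).

\bibitem{Ya} J. W. Yap, \emph{Quantitative equidistribution of small points for canonical heights}, arXiv:2410.21679.

\bibitem{Zd} A. Zdunik, \emph{Parabolic orbifolds and the dimension of the maximal measure for rational maps}, Invent. Math. \textbf{99} (1990).

\end{thebibliography}

\end{document}
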